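\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm0}{Theorem}[section]
\newtheorem{conj0}[thm0]{Conjecture}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Qp}{\mathbb Q_p}\newcommand{\St}{\mathrm{St}}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\HK}{\mathrm{HK}}
\newcommand{\alg}{\mathrm{alg}}\newcommand{\Gb}{\overline G}
\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}
\newcommand{\mult}{\mathfrak M}\newcommand{\Sh}{\widehat S}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}\newcommand{\sM}{\mathsf M}
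\newcommand{\sD}{\mathsf D}\newcommand{\bH}{\mathbf H}
\newcommand{\one}{\mathbf 1}\newcommand{\Omt}{\widetilde\Omega}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}

\title{On the locally analytic $\mathrm{Ext}^1$ conjecture in the Steinberg case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Breuil's locally analytic $\Ext^1$ conjecture for $\GL_n(\Qp)$, including its local-global part, for all $n$, all $p$ and all simple roots, when the local Galois representation is non-critical with maximal monodromy. No hypothesis is made on the residual representation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Breuil discovered that the Hodge filtration of a semi-stable Galois representation can be read from an extension of locally analytic representations. For a newform which is special at $p$, the $\mathcal L$-invariant is the class of an extension which sits just above the Steinberg representation in completed cohomology (\cite{Br0}).

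For $\GL_n(\Qp)$ he conjectured in \cite{Br1} that every step of the Hodge filtration appears in this way, through its Pl\"ucker coordinates. Breuil and Ding gave the conjecture a functorial form in \cite{BD2}, and pointed to the Steinberg case for $n\geq4$ as probably needing new methods. The aim of this article is to prove the conjecture of \cite{Br1} in that case, for every $n$.

Let us recall the statement, in the setting of \cite[\S~5.3]{BD2}. Let $F/F^+$ be a CM extension in which the places above $p$ split. Let $\mathbf G/F^+$ be a unitary group, compact at infinity, with $\mathbf G\times F\simeq\GL_n$, and let $\wp$ be a place with $F^+_\wp=\Qp$. Fix a level $U^\wp$ away from $\wp$ and an algebraic weight $W^\wp$ at the other places above $p$. The $p$-adic automorphic forms of this level and weight, with coefficients in a finite extension $E$ of $\Qp$, form a Banach representation $\Sh$ of $G=\GL_n(\Qp)$. Let $\rho:\Gal(\overline F/F)\to\GL_n(E)$ be absolutely irreducible, with Hecke ideal $\m$, and assume that $\Sh[\m]$ has non-zero locally algebraic vectors. We call all this a \emph{global datum}.

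The restriction $\rho_p$ of $\rho$ at a fixed place above $\wp$ is then de Rham with distinct Hodge--Tate weights $\underline h$. We have $\Sh[\m]^{\alg}\simeq(\pi^{\alg})^{\oplus m}$, where $\pi^{\alg}$ depends only on $\underline h$ and on the Deligne--Fontaine module $D$ of $\rho_p$. The vector space $D_{\dR}(\rho_p)=D_{\dR}$ depends only on $D$ (we take $\log p=0$). The Hodge filtration is a flag $\Fil_1\subset\dots\subset\Fil_n$ in it, indexed by dimension.

\begin{conj0}[\cite{Br1}, see {\cite[\S~1]{BD2}}]\label{conj}
For $1\le j\le n-1$ there are an admissible locally analytic representation $\pi^j(\underline h,D)$ of finite length and an isomorphism
\begin{equation}\label{iso}
\Ext^1_G\big(\pi^j(\underline h,D),\pi^{\alg}\big)\simeq\wedge^jD_{\dR},
\end{equation}
both depending only on $\underline h$ and $D$, with the following property. For every global datum with invariants $(\underline h,D)$, every embedding $\pi^{\alg}\hookrightarrow\Sh[\m]$ extends to an embedding of the non-split extension given by the line $\wedge^j\Fil_j$.
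\end{conj0}

The conjecture is known for $n=2$, where it rests on the $p$-adic Langlands correspondence (\cite{Br1}, \cite{Di2}), and essentially known for generic crystalline $\rho_p$ under Taylor--Wiles hypotheses (\cite{BD2}). In the crystalline case $\pi^j$ is semi-simple and the extension only remembers which Pl\"ucker coordinates vanish. The Hodge parameters are then found in the next layer (\cite{Di3}, \cite{BD3}).

When $N^{n-1}\ne0$ on $D$, the conjecture predicts the values of all the Pl\"ucker coordinates. For $n=3$, consecutive weights and under residual hypotheses, the extension occurring in $\Sh[\m]$ is known to determine and to depend only on the line $\wedge^j\Fil_j$ (\cite{BD1}, \cite{BD2}), but the linear isomorphism (\ref{iso}) is left open there. For general $n$, Ding treated the simple $\mathcal L$-invariants (\cite{Di1}), Qian defined higher ones by purely local means (\cite{Qi}), and He obtained local-global results which recover $\rho_p$ when $N^2=0$ (\cite{He}).

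Assume $N^{n-1}\neq0$. Recall that $\rho_p$ is \emph{non-critical} if $\Fil_j\cap\ker N^{n-j}=0$ for all $j$. By weak admissibility this is automatic when the weights are consecutive integers.

\begin{thm0}[\S~\ref{end}]\label{main}
Let $n\ge2$, let $p$ be any prime and assume $N^{n-1}\neq0$ on $D$. There are representations $\pi^j(\underline h,D)$ of finite length and isomorphisms (\ref{iso}), depending only on $\underline h$ and $D$, such that for every global datum with invariants $(\underline h,D)$ and with $\rho_p$ non-critical:

(i) every embedding $\pi^{\alg}\hookrightarrow\Sh[\m]$ extends uniquely to an embedding of the extension given by $\wedge^j\Fil_j$, and does not extend to a morphism on the extension given by any other line;

(ii) if $\pi(\rho_p)$ is the amalgamated sum of these $n-1$ extensions over $\pi^{\alg}$, then $\pi(\rho_p)^{\oplus m}$ embeds in $\Sh[\m]$.
\end{thm0}

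In particular Conjecture \ref{conj} holds in full when $N^{n-1}\ne0$ and the weights are consecutive.

That the de Rham complex of the Drinfeld space should carry the Hodge filtration is an idea of Schraen (\cite{Sc}, see also \cite{Da}, \cite{BQ}, \cite{Qi}). This complex sees $D_{\dR}$ but not its exterior powers, and the difficulty is to prove that the automorphic line satisfies the Pl\"ucker relations. We replace these quadratic relations by linear ones: a vector of $\wedge^jD_{\dR}$ lies in $\wedge^j\Fil_j$ as soon as all its $(j-1)$-fold contractions lie in $\Fil_j$. We construct $G$-equivariant $\mathcal D$-modules on $\A^n$, indexed by $j$, whose compactly supported cohomology is $\St\otimes\wedge^jE^n$, together with extensions between consecutive ones whose connecting maps are the wedge products. The first of them is close to the cone over the Drinfeld space.

These $\mathcal D$-modules come from explicit quiver representations (\S~\ref{diagrams}). To get rid of the higher obstructions to their existence we use the familiar principle that purity implies formality, with the Frobenius provided by the Hyodo--Kato stacks of \cite{ABLRS} (\S~\ref{formality}). Taking homogeneous differential forms, as one does for bounded weight modules (\cite{GS}), we obtain the following local result.

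\begin{thm0}[Theorem \ref{local}]
For $1\le j\le n-1$ there is a representation $\pi^j$ of finite length, with Orlik--Strauch constituents and irreducible socle, such that $\Ext^1_G(\pi^j,\St)$ is the dual of $\wedge^jE^n$.
\end{thm0}

On the global side we use the cohomology of $\wp$-arithmetic groups, as in \cite{KS} and \cite{Ge}, and $p$-adic uniformization. We use neither patching nor the correspondence for $\GL_2(\Qp)$.

We do not treat critical filtrations. Nor do we compare (\ref{iso}) with the isomorphism that the functors $F_\alpha$ of \cite{BD2} are conjectured to give.

We end with notation. We write $V=\Qp^n$, $G=\GL(V)$, $\Gb=\mathrm{PGL}(V)$ and $\g=\mathfrak{sl}_n$. We let $V_k\subset V$ be the standard subspace of dimension $k$ and $P_k$ its stabilizer. For a smooth representation $\sigma$ of the Levi quotient of $P_k$, $\Ind\sigma$ is the unnormalized smooth induction. For $J\subseteq\Delta=\{1,\dots,n-1\}$, $v_J$ is the smooth generalized Steinberg representation, with $v_\emptyset=\St$ and $v_\Delta=1$. In smooth representations of $\Gb$ we have (\cite{Da})
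\begin{equation}\label{extsm}
\dim\Ext^q_{\rm sm}(v_J,\St)=1\text{ if }q=|J|,\qquad\Ext^q_{\rm sm}(v_J,\St)=0\text{ otherwise}.
\end{equation}
We write $\Ext^1_G$ for extensions of admissible locally analytic representations, and $\cF_P^G(N,\sigma)$ for the bi-exact functor of Orlik and Strauch. If $P$ is maximal, $N$ is simple of infinite dimension and $\sigma$ is irreducible, then $\cF_P^G(N,\sigma)$ is irreducible (\cite{OS}) and determines $(P,N,\sigma)$ (\cite[Cor.~2.7]{Br2}). In \S~\ref{dmod} the coefficients are $\Qp$. From \S~\ref{reps} on we extend scalars to $E$.

\section{Equivariant $\mathcal D$-modules on affine space}\label{dmod}

We attach $G$-equivariant modules over the Weyl algebra to certain quiver representations.

\subsection{Cubes and diagrams}\label{diagrams}

We define the quiver representations and compute their cohomology.

Put $\chi_a=|\cdot|^{a-(n+1)/2}$. Let $I\subseteq[1,n]$ have $k$ elements. A smooth representation $\sigma$ of finite length of the Levi of $P_k$ is \emph{of type $I$} if the cuspidal support of $\sigma\delta_{P_k}^{-1/2}$ consists of the $\chi_a$ ($a\in I$) on $\GL(V_k)$ and of the other $\chi_a$ on $\GL(V/V_k)$. The trivial representation has type $[1,k]$. Second adjointness and the Jacquet module of $\St$ give, for $\sigma$ trivial on the centre of $G$,
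\begin{equation}\label{initial}
\Ext^*_{\rm sm}(\Ind\sigma,\St)=0\quad\text{if $\sigma$ has type $I\neq[1,k]$.}
\end{equation}

A \emph{cube} is a finite-dimensional vector space $\cC=\bigoplus_{J\subseteq\Delta}\cC_J$ with commuting endomorphisms $g_i$ ($i\in\Delta$) of square zero, where $g_i$ maps $\cC_J$ to $\cC_{J\cup\{i\}}$ and $\cC_{J\cup\{i\}}$ to $\cC_J$ for $i\notin J$. It is \emph{$I$-induced} if all the maps $\cC_J\to\cC_{J\cup\{i\}}$ are bijective when $i\in I$, $i+1\notin I$, and all the maps $\cC_{J\cup\{i\}}\to\cC_J$ are bijective when $i\notin I$, $i+1\in I$. In these two cases we say that $i$ is \emph{mixed}.

\begin{lem}\label{cube}
There is an exact functor $\cC\mapsto\cC^\sharp$ from cubes to smooth representations of $\Gb$ which sends the simple cube at $J$ to $v_J$. On $I$-induced cubes we have $\cC^\sharp=\Ind\sigma(\cC)$, where $\sigma$ is an exact functor to representations of type $I$ which sends distinct simple objects to distinct irreducible representations.
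\end{lem}

\begin{proof}
Consider the representations in the Iwahori block on which the Bernstein centre acts as on $\St$. Since $(\chi_1,\dots,\chi_n)$ is regular, their Jacquet modules are semi-simple. By second adjointness, the principal series attached to the $n!$ orderings of the $\chi_a$ are projective generators. Such a principal series is the cover of $v_J$, where $J$ is the set of $i$ such that $\chi_{i+1}$ precedes $\chi_i$.

The morphisms between two of them form a line, spanned by a standard intertwining operator, and these operators satisfy the braid relations. The two operators which exchange neighbours $\chi_a,\chi_b$ have both composites zero if $|a-b|=1$. Otherwise they become inverse to each other after a rescaling which depends only on $(a,b)$. So the finite length objects of our category are the cubes.

The same description holds for the Levi of $P_k$, with only the non-mixed $i$. Induction sends principal series to principal series and intertwining operators to intertwining operators. It is therefore the functor which extends a cube on the non-mixed directions to an $I$-induced cube.
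\end{proof}

A \emph{word} is an element $b=(b_1,\dots,b_{2n-1})=(s_1,e_1,s_2,\dots,e_{n-1},s_n)$ of $\{0,1\}^{2n-1}$. We identify it with $(I,J)=(\{a:s_a=1\},\{i:e_i=1\})$. A \emph{diagram} is a finite-dimensional vector space $\cX=\bigoplus_b\cX_b$ with commuting endomorphisms $f_1,\dots,f_{2n-1}$ of square zero, $f_r$ changing the $r$-th letter, such that:
\begin{itemize}
\item for each $I$, the cube $\cX_I=(\bigoplus_J\cX_{I,J},f_{2i})$ is $I$-induced;
\item the $\cX_b$ carry a $\mathbb Z$-grading, the \emph{weight}, for which the maps changing some $s_a$ from $0$ to $1$ have degree $1$ and all other maps have degree $0$.
\end{itemize}
Call $b$ \emph{reduced} if $J$ contains no mixed $i$. The words which differ from a reduced $b$ only at mixed $e_i$ span a simple diagram $S_b$. We have $(S_b)_I^\sharp=\Ind\sigma_b$ with $\sigma_b$ irreducible, and its constituents are the $v_{J'}$ with $J'\supseteq J$ and $J'\setminus J$ mixed. Filtering first by $2\cdot\text{weight}-|I|$, we see that every diagram is an iterated extension of diagrams $S_b$.

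On $\bigoplus_I\cX_I^\sharp$ the operator $\partial=\sum_a(-1)^{|I\cap[1,a-1]|}f_{2a-1}$ has square zero. Write $\partial=\partial^++\partial^-$, where $\partial^+$ raises $|I|$ and $\partial^-$ lowers it. We get two complexes $K^\pm(\cX)$ of smooth representations, graded by $|I|$.

Put $b_0=b_{2n}=0$. A \emph{wall} of $b$ is a $w\in[1,2n]$ with $b_{w-1}\neq b_w$, and it is \emph{rising} if $b_w=1$. Words correspond to even sets of walls, and changing the $r$-th letter toggles $r$ and $r+1$. The number of walls is $2j(b)$, where
\begin{equation}\label{walls}
j(b)=|I|-u(b)+v(b).
\end{equation}
Here $u(b)$ counts the $i\in J$ with $i,i+1\in I$, and $v(b)$ counts the $i\in J$ with $i,i+1\notin I$.

On the vector space with basis the subsets of $[1,2n]$, let $w^+$ add $w$ and let $w^-$ remove $w$, without signs, the result being $0$ when this is impossible. Write $\{r,r+1\}=\{o,w\}$ with $o$ odd and $w$ even. Given $a\in[1,n]$ and $t\in\{0,1\}$, put
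$$f_r=o^+(w^-+tw^+)\ \text{ if }w=2a,\qquad f_r=o^+w^-\ \text{ otherwise}.$$
Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\Qp^n$, a space on which $G$ acts trivially.

\begin{lem}\label{quiver}
(i) For $t=0$ the words with $j(b)=j$ span a diagram $\cY_j$. It contains $S_{b(j)}$ as a subdiagram, where $b(j)=([1,j],\emptyset)$. For $t=1$ the subquotient spanned by the words with $j(b)\in\{j-1,j\}$ is a diagram $\cE_{j,a}$, and up to shifts of weights we have an exact sequence
\begin{equation}\label{ses}
0\to\cY_j\to\cE_{j,a}\to\cY_{j-1}\to0.
\end{equation}
(ii) The cohomology of each of $K^\pm(\cY_j)$ is $\St\otimes\wedge^j\Qp^n$, in degree $j$. For $K^+$, the connecting map of (\ref{ses}) is $\epsilon_a\wedge-$.
\end{lem}

\begin{proof}
(i) We have $f_r^2=0$ since $(o^+)^2=0$. For the same reason $f_rf_{r+1}=f_{r+1}f_r=0$ if $r+1$ is odd. If $r+1$ is even, $f_r$ and $f_{r+1}$ have the same factor at $r+1$, so they commute. Other pairs involve disjoint walls.

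If $i$ is mixed, exactly one of $2i$, $2i+1$ is a wall, and $f_{2i}$ moves it from $2i$ to $2i+1$. This changes $e_i$ from $s_{i+1}$ to $s_i$, so the cubes are $I$-induced.

Give $b$ the weight $a\,j(b)-\sum\lfloor w/2\rfloor$, the sum being over the rising walls. It goes up by $1$ when a rising wall moves from $2c$ to $2c-1$ or is created at $2a-1$. These are exactly the cases where some $s_c$ goes from $0$ to $1$. In all other cases it is unchanged.

Finally $b(j)$ has walls $[1,2j]$. The only possible move is from $2j$ to $2j+1$, and after it no move is possible.

(ii) By exactness of $\sharp$ we may work at one vertex $J$. Summing over $j$, the complex is then a tensor product over $c\in[1,n]$ of two-term complexes. The $c$-th factor is acyclic for $\partial^+$ if $(e_{c-1},e_c)=(0,1)$, and for $\partial^-$ if $(e_{c-1},e_c)=(1,0)$, where $e_0=e_n=0$. If $J\neq\emptyset$ both patterns occur. If $J=\emptyset$ the differentials vanish, $j(b)=|I|$, and the term in $t$ of $\partial^+$ adds $a$ to $I$ with the sign of $\epsilon_a\wedge-$.
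\end{proof}

\subsection{A formality result}\label{formality}

We show that sheaves carried by the rational linear subspaces have no negative extensions once Frobenius is taken into account.

We use the following from \cite[\S\S~6--7]{ABLRS}. Let $Z$ be a quasi-finite dimensional arc-stack over $\Qp$, for instance the quotient of a projective space by a locally profinite group. It has a Hyodo--Kato stack $Z^{\HK}$ over $\mathfrak B=(\mathrm{Spd}\,\Qp)^{\HK}$. The categories $D(Z^{\HK})$ form a six-functor formalism with excision, proper base change, Poincar\'e duality and the projective bundle formula. The Tate twist $(r)$ multiplies Frobenius by $p^{-r}$. Locally profinite groups act smoothly. The analytic de Rham stack $Z^{\dR}$ is the fibre of $Z^{\HK}$ at a $\Qp$-point of $\mathfrak B$. Finally $\mathfrak B=\mathfrak Y^{\dR}/\varphi^{\mathbb Z}$, where $\mathfrak Y$ is the quotient by $\mathbb Z_p^\times$ of a punctured perfectoid disc. The cohomology of $\mathfrak Y^{\dR}$ is $\Qp$ in degree $0$ and a line $\Qp\,d\log T$, on which $\varphi=p$, in degree $1$.

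Let $\mathcal K$ be an extension of $\one(-1)$ by $\one$ on $\mathfrak B$ with class $d\log T$. Let $\Lambda=\varinjlim\mathrm{Sym}^k\mathcal K$ be the ind-algebra obtained by adjoining $\log T$. Its cohomology on $\mathfrak Y^{\dR}$ is $\Qp$, in degree $0$. Hence
\begin{equation}\label{base}
R\Gamma(\mathfrak B,\Lambda(r))=0\ \text{ for }r\ne0,\qquad R\Gamma(\mathfrak B,\Lambda)=\Qp\oplus\Qp[-1].
\end{equation}
We work with $\Lambda$-modules in ind-objects of $D(Z^{\HK})$ and write $A$ for $A\otimes\Lambda$. The morphisms from $A$ to $B$ are thus computed by $\varinjlim R\Hom(A,B\otimes\mathrm{Sym}^k\mathcal K)$. We fix a splitting of the de Rham fibre of $\mathcal K$. It defines an exact functor from $\Lambda$-modules to $D(Z^{\dR})$ which extends the pull-back functor.

Let $\PP^n=\PP(V\oplus\Qp)$ be the compactification of the analytic affine space $\A^n$ of $V$, and let $\PP^k=\PP(V_k\oplus\Qp)$. For $\sigma$ of type $I$ with $|I|=k$, let $\one(\sigma)$ be the direct image of $\sigma$ by the proper map $\PP^k/P_k\to\PP^n/G$. Its cohomology on $\PP^n$ is $\bigoplus_{s=0}^k\Ind\sigma\cdot h^s$, where $h$ is the hyperplane class.

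\begin{lem}\label{pure}
Let $\sigma,\sigma'$ have types $I,I'$ and let $s\in\mathbb Z$. Then $\Hom(\one(\sigma),\one(\sigma')(s)[2s+q])=0$ for $q<0$. For $q=0$, a morphism acts on cohomology as $\phi\,h^s$ with $\phi\in\Hom_G(\Ind\sigma,\Ind\sigma')$, and is determined by this action. Every $\phi$ occurs if $|I'\setminus I|\le s\le|I'|$.
\end{lem}

\begin{proof}
Put $k=|I|$, $k'=|I'|$ and $t=k'-s$. By adjunction and Poincar\'e duality on $\PP^{k'}$, we must compute
$$R\Hom_{P_{k'}}\big(R\Gamma(\PP^{k'},\one(\sigma)),\ \sigma'(-t)[-2t]\big).$$
Stratify the profinite Grassmannian $G/P_k$ by $\delta(U)=\dim(U\cap V_{k'})$. The fibre over $U$ is a projective space of dimension $\delta(U)$. So the stratum $\delta$ contributes $\bigoplus_{i=0}^\delta A_\delta(-i)[-2i]$, where $A_\delta$ is the corresponding graded piece of $\Ind\sigma$. By (\ref{base}) only the terms with $i=t$ matter. They make up $A_{\ge t}\,h^t$, where $A_{\ge t}$ is the quotient of $\Ind\sigma$ given by restriction to $\{\delta\ge t\}$, and is zero if $t<0$. Our complex is therefore
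$$R\Hom_{P_{k'}}(A_{\ge t},\sigma')\otimes R\Gamma(\mathfrak B,\Lambda),$$
the first factor being computed in smooth representations. It lives in degrees $\geq0$. By Frobenius reciprocity its $H^0$ consists of the $\phi$ which factor through $A_{\ge t}$. By construction $\phi$ is the induced map from $\Ind\sigma\cdot h^t$ to $\Ind\sigma'\cdot h^{k'}$, and morphisms commute with $h$.

By the geometric lemma, the Jacquet module of $A_\delta$ puts exactly $\delta$ of the $\chi_a$ ($a\in I$) on $\GL(V_{k'})$. It can map to $\sigma'$ only if $\delta=|I\cap I'|$. So every $\phi$ factors through $A_{\ge t}$ when $0\le t\le|I\cap I'|$.
\end{proof}

\subsection{Realization of diagrams}

We turn diagrams into modules over the Weyl algebra of $V$.

Let $x_1,\dots,x_n$ be the coordinates on $V$. Let $\mathcal O_k$ be the space of series $\sum c_\alpha x^\alpha$, where $\alpha_1,\dots,\alpha_k<0\le\alpha_{k+1},\dots,\alpha_n$ and $|c_\alpha|$ grows at most exponentially. This is the compactly supported cohomology of the germ of $\A^n$ along $\A^k$, which lives in degree $k$. Let $\sM(\sigma)$ be the space of sections of the $G$-equivariant sheaf on $G/P_k$, with stalk $\sigma\otimes\mathcal O_k$, obtained by letting the subspace vary.

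For a module $\sM$ over the Weyl algebra, $\sM\otimes\wedge^\bullet V^\vee$ carries the de Rham differential $d$ and the contraction $\iota$ with the Euler vector field. Let $\Omt\subset\A^n$ be the complement of the rational hyperplanes. It is a $\mathbb G_m$-torsor over the Drinfeld space $\Omega$. Let $\cY_1'\subset\cY_1$ be the subdiagram spanned by the words for which $1$ is a wall.

\begin{prop}\label{real}
There is an exact functor $\cX\mapsto\sM(\cX)$ from diagrams to solid modules over the Weyl algebra with a compatible locally analytic action of $G$, such that:

(i) $\sM(S_b)=\sM(\sigma_b)$;

(ii) the cohomology of $\sM(\cX)\otimes\wedge^\bullet V^\vee$ for $d$ (resp.\ $\iota$) is that of $K^+(\cX)$ (resp.\ $K^-(\cX)$), compatibly with morphisms and connecting maps;

(iii) there is an exact sequence $0\to\sM(S_{b(0)})\to H^n_c(\Omt,\mathcal O)\to\sM(\cY_1')\to0$.
\end{prop}

\begin{proof}
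{\bf Step 1.} Let $\mathcal P$ be the additive category of finite sums of objects $\one(\sigma)(s)[2s]$. Its mapping spaces are discrete by Lemma \ref{pure}. So its inclusion extends uniquely to an exact functor, totalization, on bounded complexes of $\mathcal P$ (\cite[\S~7.4]{BCKW}).

Given $\cX$, let $\sigma_{I,s}$ be attached by Lemma \ref{cube} to the part of weight $s$ of $\cX_I$. Put $\one(\sigma_{I,s})(s)[2s]$ in degree $2s-|I|$. By Lemma \ref{pure}, the components of $\partial^+$ lift to morphisms of the form $\phi\,h$, and those of $\partial^-$ lift to morphisms of the form $\phi\,h^0$. Both raise the degree by $1$. Their sum has square zero, since this can be checked on cohomology.

Totalize this complex, pass to the de Rham stack and restrict to $\A^n/G$. We obtain an object $R(\cX)$, which does not see shifts of the weight. Since $\sigma\mapsto\one(\sigma)$ is exact, $R$ sends short exact sequences to triangles. Moreover $R(S_b)=\one(\sigma_b)[|I|]$.

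\smallskip\noindent{\bf Step 2.} Let $\sM(\cX)$ be the compactly supported cohomology of the pull-back of $R(\cX)$ along $\A^n\to(\A^n)^{\dR}$. This map is equivariant for the locally analytic group $G$, and $(\A^n)^{\dR}$ is the quotient of $\A^n$ by the germ of the group of translations. So $G$ and the Weyl algebra act on $\sM(\cX)$. The de Rham stack of a closed subspace pulls back to its overconvergent neighbourhood (\cite[\S~1.2]{ABLRS}). Proper base change then shows that $\sM(S_b)$ is $\sM(\sigma_b)$, in degree $0$. Hence every $\sM(\cX)$ lies in degree $0$, and $\sM$ is exact.

\smallskip\noindent{\bf Step 3.} The de Rham complex of $\sM(\cX)$ computes $R\Gamma_c((\A^n)^{\dR},R(\cX))$, and its Koszul complex for $\iota$ computes the fibre of $R(\cX)$ at $0$. These two functors already exist on $\Lambda$-modules. They send $\one(\sigma)$ to $\Ind\sigma\cdot h^k$ and to $\Ind\sigma\cdot h^0$ respectively. The first keeps $\partial^+$ and kills $\partial^-$, and the second does the opposite. By (\ref{base}) there are no negative extensions between objects $A(s)[2s]$ with $A$ a smooth representation. By the uniqueness in Step 1, the two functors applied to $R(\cX)$ are therefore $K^+(\cX)$ and $K^-(\cX)$. This proves (ii).

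\smallskip\noindent{\bf Step 4.} The extension by zero of the constant sheaf of $\Omt$ has a resolution by restriction maps
$$\one(\tau_n)\to\one(\tau_{n-1})\to\dots\to\one(\tau_0),\qquad\tau_k=1_{\GL_k}\boxtimes\St_{\GL_{n-k}}.$$
This is the fundamental complex of \cite[\S~2]{Or} for the cone, in which the flags above a given subspace are contracted by the Solomon--Tits theorem. It is a complex in $\mathcal P$, and $\tau_0=\sigma_{b(0)}$. The constituents of $\cY_1'$ are the $S_b$ with $b=([1,k],[1,k-1])$ for $1\le k\le n$, and $\sigma_b=\tau_k$. The space $\Hom_G(\Ind\tau_k,\Ind\tau_{k-1})$ is a line, and the differentials are non-zero in both complexes. So the complex attached to $\cY_1'$ is isomorphic to the resolution deprived of its last term. This proves (iii).
\end{proof}

\section{The representations $\pi^j$}\label{reps}

We define $\pi^j$ and compute its socle and its extensions with $\St$.

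\subsection{Some preliminaries}

We study the homogeneous forms of degree zero with coefficients in $\sM(\cX)$.

Let $\mathbf e=\sum x_a\partial/\partial x_a$. On $i$-forms we have $d\iota+\iota d=\mathbf e+i$. Division by non-zero integers preserves exponential growth. So $\sM(\sigma)$, and then by d\'evissage $\sM(\cX)$, is the direct sum of the generalized kernel $\sM_{-i}$ of $\mathbf e+i$ and of a subspace on which $\mathbf e+i$ is bijective. We put
$$\Psi^i(\cX)=\sM(\cX)_{-i}\otimes\wedge^iV^\vee,$$
and we define $\Psi^i(\sigma)$ and $\Psi^i(\Omt)$ in the same way from $\sM(\sigma)$ and $H^n_c(\Omt,\mathcal O)$. The functors $\Psi^i$ are exact, and $\Psi^\bullet$ has the same cohomology as $\sM\otimes\wedge^\bullet V^\vee$, for $d$ and for $\iota$.

For a reduced word $b$ with $0<k=|I|<n$, put $C_b=\cF_{P_k}^G(L(-\alpha_k),\sigma_b)$. Here $L(-\alpha_k)$ is the simple module whose highest weight is minus the simple root outside the Levi of $P_k$.

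\begin{lem}\label{simple}
Let $b$ be a reduced word, $k=|I|$ and $1\le j\le n-1$. Let $A$ be a smooth representation of $\Gb$ of finite length.

(i) $\Psi^i(\sigma_b)$ is an admissible representation of $\Gb$ of finite length, with the generalized infinitesimal character of the trivial representation. Its smooth constituents are those of $\Ind\sigma_b$ if $i=k$, and there are none if $i\neq k$. The others are of the form $C=\cF_{P_k}^G(N,\sigma_b)$ with $N$ simple of infinite dimension.

(ii) $\Hom_G$ and $\Ext^1_G$ vanish in both directions between $\Psi^j(\sigma_b)$ and $A$.

(iii) If $C$ is as in (i) and $C\ne C_b$, then $\Ext^1_G(C,A)=\Ext^1_G(A,C)=0$. Moreover $\Ext^1_G(C_b,\St)=0$ unless $b=b(k)$.

(iv) Let $k=j$. Then $C_b$ occurs at most twice in $\Psi^j(\sigma_b)$. It occurs in every subrepresentation and in every quotient which has a smooth constituent.
\end{lem}

\begin{proof}
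By its definition, $\cF_P^G(N,\sigma)$ is the space of sections of the equivariant sheaf on $G/P$ with stalk $\sigma\otimes N^\dagger$, where $N^\dagger$ is the space of linear forms on $N$ of at most exponential growth. Such a sheaf is determined by its stalk as a $(\g,P)$-module.

(i) Let $N^i$ be the restricted dual of the span of the monomial $i$-forms of degree zero with coefficients in $\mathcal O_k$. It lies in the parabolic category $\mathcal O$ of $P_k$. The operators $x_a\partial/\partial x_c$ multiply monomials by integers, and factorials have exponential $p$-adic size. So the stalk of $\Psi^i(\sigma_b)$ is $\sigma_b\otimes N^{i\dagger}$, that is $\Psi^i(\sigma_b)=\cF^G_{P_k}(N^i,\sigma_b)$ (compare \cite[\S~2]{Or}).

The only monomial form of weight zero is $d\log x_1\wedge\dots\wedge d\log x_k$, and it spans the cohomology. Every finite-dimensional representation of $\Gb$ has a zero weight. So the only finite-dimensional constituent of $\bigoplus N^i$ is one trivial module in $N^k$. The assertion on the infinitesimal character is an identity between differential operators. It holds because the $i$-forms of degree zero on $\A^n\setminus0$ are an extension of the $(i-1)$-forms by the $i$-forms on $\PP^{n-1}$.

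(ii) Move the factor $\wedge^jV^\vee$ to the other argument. The Casimir element of $\mathfrak{gl}_n$ acts on $\sM(\sigma_b)_{-j}$ by $\mathbf e(\mathbf e+n-1)=-j(n-1-j)\le0$. It acts on $A\otimes\wedge^jV$ by $j(n+1-j)>0$.

(iii) A generator of the centre of the Levi subalgebra has finite-dimensional eigenspaces on $N^\dagger\otimes\wedge^\bullet\g$ and is invertible away from its kernel. By Cartan's homotopy formula, and since $G/P_k$ is profinite,
$$H_q(\g,C)=\Ind\sigma_b\otimes H^q(\g,N)^\vee,\qquad H^q(\g,C)=\Ind\sigma_b\otimes H_q(\g,N)^\vee.$$
These vanish for $q=0$. They vanish for $q=1$ unless $N=L(-\alpha_k)$, because the radical of the Verma module of highest weight $0$ is generated by the weights $-\alpha$ with $\alpha$ simple. An extension $Y$ of $C$ by $A$ is split by $\g Y$ if the connecting map $H_1(\g,C)\to A$ is zero. An extension $Y$ of $A$ by $C$ is split by $Y^\g$ if $A\to H^1(\g,C)$ is zero. Finally $\Hom_G(\Ind\sigma_b,\St)\ne0$ forces $J=\emptyset$, and $I=[1,k]$ by (\ref{initial}).

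(iv) The weight $-\alpha_j$ has multiplicity $2$ in $N^j$. A subrepresentation or quotient in which $C_b$ does not occur is, by (iii), the direct sum of a smooth representation and of one without smooth constituents. The smooth summand is zero by (ii).
\end{proof}

It follows that $\Psi^i(\cX)$ is admissible of finite length for every diagram $\cX$.

\begin{lem}\label{centre}
Let $\cX$ be $\cY_j$ with $1\le j\le n-1$, or $\cE_{j,a}$ with $2\le j\le n-1$. Then the centre of $G$ acts trivially on $\Psi^\bullet(\cX)$, and $d\iota+\iota d=0$ on it.
\end{lem}

\begin{proof}
Each $S_b$ occurs at most once in $\cX$, and distinct monomials have distinct weights. So for $1\le i\le n-1$ the representation $\sM(\cX)_{-i}$ is multiplicity free; by the value of the Casimir element it has no locally algebraic constituent. Its nilpotent endomorphisms therefore vanish, which gives the result for these $i$. For the two remaining degrees, $d$ is injective on $\Psi^0$ and surjective onto $\Psi^n$ by Lemma \ref{quiver} and Proposition \ref{real}.
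\end{proof}

\subsection{The local theorem}

Fix $1\le j\le n-1$. Put $\Theta=\Psi^j(\cY_j)$, and let $B\subset Z\subset\Theta$ be the exact and the closed forms. Thus $Z/B=\St\otimes\wedge^jE^n$.

By Lemma \ref{simple} and (\ref{walls}), $\St$ occurs $\binom nj$ times in $\Theta$ and does not occur in $\Psi^i(\cY_j)$ for $i\ne j$. Let $K$ be the largest subrepresentation of $\Theta$ in which $\St$ does not occur. It contains $B$ and $\iota\Psi^{j+1}(\cY_j)$, and the socle of $\Theta/K$ is $(K+Z)/K\simeq Z/B$. We define $\pi^j=\Theta/(K+Z)$, so that
\begin{equation}\label{univ}
0\to\St\otimes\wedge^jE^n\to\Theta/K\to\pi^j\to0.
\end{equation}
Let $\sD$ be the dual of $E^n$. For $\ell\in\wedge^j\sD$, let $\pi^j_\ell$ be the push-out of (\ref{univ}) along $\ell$.

\begin{thm}\label{local}
(i) The map $\ell\mapsto\pi^j_\ell$ is an isomorphism $\wedge^j\sD\simeq\Ext^1_G(\pi^j,\St)$.

(ii) The socle of $\pi^j$ is the irreducible representation $C_{b(j)}$.

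(iii) If $\ell(\epsilon_1\wedge\dots\wedge\epsilon_j)\neq0$, the socle of $\pi^j_\ell$ is $\St$.
\end{thm}

\begin{proof}
{\bf Step 1.} By Lemma \ref{simple} (ii), $\Hom_G(\Theta,\St)=\Ext^1_G(\Theta,\St)=0$. Since $\Hom_G(K,\St)=0$, the same holds for $\Theta/K$. Now (i) follows from (\ref{univ}).

\smallskip\noindent{\bf Step 2.} The endomorphism $c=\iota d$ of $\Psi^\bullet=\Psi^\bullet(\cY_j)$ has square zero. We show by descending induction that for $i\geq j$ its kernel on $\Psi^i$ is $\ker d+\iota\Psi^{i+1}$. Recall that $d$ and $\iota$ are exact in degrees $>j$.

Suppose $\iota dy=0$. Then $dy=\iota z$ with $z\in\Psi^{i+2}$, and $\iota dz=-d\iota z=0$. By induction $z=dz'+\iota z''$. Hence $dy=-d\iota z'$, so $y+\iota z'$ is closed. In particular $\ker(c|\Theta)\subseteq K+Z$.

\smallskip\noindent{\bf Step 3.} We show that $\pi^j$ has no smooth subrepresentation. Fix a composition series of $\cY_j$ which starts with $S_{b(j)}$. For $Y\subseteq\Theta$, write $\mathrm{gr}_bY\subseteq\Psi^j(\sigma_b)$ for the induced graded pieces. Note that $C_b$ occurs in no $\Psi^j(\sigma_{b'})$ with $b'\neq b$.

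Suppose $Y\supset K+Z$ and $Y/(K+Z)$ is smooth and irreducible. The extension $Y/K$ is not split, so $Y/(K+Z)=v_{\{i\}}$ for some $i$, by (\ref{extsm}). By Step 2, $v_{\{i\}}$ occurs in $cY$, hence in some $\mathrm{gr}_b(cY)$. Then $|I|=j$ and $J\subseteq\{i\}$. Now (\ref{walls}) gives $u(b)=v(b)$, so $J=\emptyset$ and $\St$ occurs in $\Psi^j(\sigma_b)$.

By Lemma \ref{simple} (iv), $C_b$ occurs in $cY$. But $cY$ is both a subrepresentation of $\ker c$ and isomorphic to $Y/\ker c$. So $C_b$ occurs twice in $Y$, hence twice in $K$. It therefore does not occur in $\Psi^j(\sigma_b)/\mathrm{gr}_bK$. By Lemma \ref{simple} (iv) again, this quotient has no smooth constituent. So $\St$ occurs in $K$, a contradiction.

\smallskip\noindent{\bf Step 4.} An irreducible subrepresentation $C$ of $\pi^j$ satisfies $\Ext^1_G(C,\St)\neq0$. By Step 3 and Lemma \ref{simple} (iii), $C=C_{b(j)}$. The closed forms in $\Psi^j(\sigma_{b(j)})\subseteq\Theta$ have smooth constituents. So $C_{b(j)}$ occurs in $Z$, hence in $B$ and in $K$. It thus occurs at most once in $\pi^j$, which is non-zero by (i). This proves (ii).

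Suppose (iii) fails. Then there is $Y\supseteq K$ such that $C_{b(j)}$ occurs in $Y/K$ and $Y/K$ meets the socle in $\St\otimes\ker\ell$. Thus $C_{b(j)}$ occurs twice in $Y$. As above, the image of $\Psi^j(\sigma_{b(j)})$ in $\Theta/Y$ has no smooth constituent. But this image contains that of $\St\otimes\epsilon_1\wedge\dots\wedge\epsilon_j$, which is non-zero.
\end{proof}

\section{Local-global compatibility}

We determine the line $\ell$ selected by a global datum.

We fix a global datum with $N^{n-1}\neq0$ and $\rho_p$ non-critical. Thus $\pi^{\alg}=\St\otimes L$, where $L$ is an irreducible algebraic representation twisted by a smooth character. Because of the uniqueness in Theorem \ref{main}, we may replace $U^\wp$ by a sufficiently small neat normal subgroup.

\subsection{Cohomology of $\wp$-arithmetic groups}

We show that only the smooth constituents contribute to this cohomology.

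The space $\Sh$ is a finite sum of continuous inductions of $W^\wp$ from discrete cocompact subgroups of $G$. Let $\Gamma_1,\dots,\Gamma_r$ be their images in $\Gb$, which are torsion free. Since $\St\otimes L$ embeds in $\Sh$, the central elements of these subgroups act trivially on $\xi=L^\vee\otimes W^\wp$. So $\xi$ is a representation of the $\Gamma_i$. For a bounded complex $Y$ of admissible representations of $\Gb$, put
$$\bH^q(Y)=\Big(\bigoplus_iH^q(\Gamma_i,Y^\vee\otimes\xi)\Big)_\m.$$
If $Y$ is a representation, $\bH^0(Y)=\Hom_G(Y\otimes L,\Sh)_\m$. Put $\mult=\Hom_G(\pi^{\alg},\Sh[\m])$.

\begin{prop}\label{invisible}
(i) If $Y$ is smooth, then $\bH^q(Y)=\Ext^q_{\rm sm}(Y,\St)\otimes\mult$.

(ii) If $C$ is a non-smooth constituent of some $\Psi^i(\sigma_b)$, then $\bH^*(C)=0$.
\end{prop}

\begin{proof}
Let $\mathcal A=\bigoplus_i\Ind_{\Gamma_i}^{\Gb}\xi$ (smooth induction). This is the space of classical forms of weight $\xi$. It is semi-simple under $\Gb$ and the Hecke algebra, and $\mathcal A_\m=\St\otimes\mult$. So (i) is Shapiro's lemma. We prove (ii).

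\smallskip\noindent{\bf Step 1.} We recall why $\Sh[\m]$ contains no irreducible $\cF_P^G(N,\sigma)$ with $N$ of infinite dimension and $\sigma$ a constituent of a principal series. By \cite[Th.~4.3]{Br3}, it would give a point over $\rho$ of the eigenvariety at $\wp$ (\cite{Ch}) whose weight is integral and not dominant. Let $(\delta_1,\dots,\delta_n)$ be its parameter. The weights of the $\delta_i$ are a permutation of $h_1>\dots>h_n$.

Classical points accumulate at this point, and $\rho$ deforms over a finite cover of a neighbourhood since it is absolutely irreducible. By \cite[Cor.~6.3.10, Th.~6.3.13]{KPX}, $\rho_p$ has a triangulation $(\delta_i')$ such that each $\delta_1\cdots\delta_i/\delta'_1\cdots\delta'_i$ is an algebraic character of weight $\ge0$. But $\rho_p$ has only one triangulation, and $\delta_i'$ has weight $h_i$ because $\rho_p$ is non-critical. So $\delta_i$ has weight $h_i$, and the weight is dominant, a contradiction.

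\smallskip\noindent{\bf Step 2.} Let $Y$ be a locally analytic principal series of $\Gb$ attached to a Verma module of highest weight $w\cdot0$ with $w\ne1$. By \cite[\S\S~2--3]{KS}, $Y$ is resolved by the Koszul complex of $n-1$ commuting operators $U_i-c_i$ ($c_i\in E^\times$) on the compact induction of a Banach representation of an Iwahori subgroup. The operator $\prod U_i$ is compact on the $\Gamma_i$-coinvariants, and remains so after twisting by $\xi^\vee$.

So $\bigoplus_iH_*(\Gamma_i,Y\otimes\xi^\vee)$ is the Koszul homology of a finite-dimensional Hecke module. Being finite-dimensional, it is dual to the cohomology of $Y^\vee\otimes\xi$. A Koszul complex on a finite-dimensional space is acyclic as soon as its $H_0$ vanishes. Hence $\bH^*(Y)\neq0$ would give a non-zero map $Y\otimes L\to\Sh[\m]$. By Step 1 its image would contain $\St\otimes L$. This is impossible: the summand of $Y\otimes L$ with the infinitesimal character of $L$ is attached to a non-dominant Verma module, so it has no locally algebraic constituent.

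\smallskip\noindent{\bf Step 3.} Let $P_{\min}$ be the Borel subgroup. By descending induction on $w$, Step 2 gives $\bH^*(\cF_{P_{\min}}^G(L(w\cdot0),\chi))=0$ for all $w\ne1$ and all smooth $\chi$. Every irreducible constituent $C$ of these representations is a quotient of one of them. Choose $C$ and a minimal $q$ with $\bH^q(C)\neq0$. The long exact sequence then gives a contradiction. The representations in (ii) are among these $C$.
\end{proof}

The same d\'evissage shows that the groups are finite-dimensional before localization. So localizing at $\m$ amounts to taking a generalized eigenspace.

For $0\le j\le n$, let $\Psi^{\le j}$ be the quotient complex $[\Psi^0\to\dots\to\Psi^j]$, and put $\bH^q_j(\cX)=\bH^q(\Psi^{\le j}(\cX))$. There are natural maps $\bH^q_j\to\bH^q_n$, compatible with long exact sequences.

\begin{lem}\label{degree}
Let $b$ be a reduced word and $k=|I|$. If $k>j$ then $\bH^*_j(S_b)=0$. If $k\le j$ then
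$$\bH^q_j(S_b)=\bH^q_n(S_b)=\Ext^{q+k}_{\rm sm}(\Ind\sigma_b,\St)\otimes\mult.$$
This vanishes unless $I=[1,k]$ and $q\ge2v(b)-j(b)$.
\end{lem}

\begin{proof}
Only the term $\Psi^k(\sigma_b)$ has smooth constituents, so the equalities follow from Proposition \ref{invisible}. By (\ref{initial}) and (\ref{extsm}), the $\Ext$ group vanishes unless $I=[1,k]$ and $q+k\geq|J|=u(b)+v(b)$. We conclude by (\ref{walls}).
\end{proof}

\subsection{The Drinfeld space and the Hodge filtration}\label{hodge}

We identify $\sD$ with $D_{\dR}$ in a way which does not depend on the global datum.

Let $X=\coprod_i\Gamma_i\backslash\Omega$, a smooth projective variety. Let $\Phi_j\subseteq H^{n-1}_{\dR}(X,\xi)_\m$ be the image of $H^{n-1}(X,\Omega_X^{\ge n-j}\otimes\xi)_\m$. By Lemma \ref{quiver} and Propositions \ref{real} and \ref{invisible},
$$\bH_n^{-i}(\cY_i)=\wedge^i\sD\otimes\mult.$$

\begin{lem}\label{theta}
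The map $\Psi^\bullet(\Omt)\to\Psi^\bullet(\cY_1)$ induces an isomorphism $\theta:\sD\otimes\mult\to H^{n-1}_{\dR}(X,\xi)_\m$. It sends the image of $\bH^{-1}_j(\cY_1)$ into $\Phi_j$.
\end{lem}

\begin{proof}
If $S_b$ is a constituent of $\cY_1/\cY_1'$ and $I$ is an initial segment, then $I=\emptyset$ and $v(b)=1$. So by Lemma \ref{degree}, $\bH^q_n(\cY_1/\cY_1')=0$ for $q\le0$. Also $\bH^q_j(S_{b(0)})=0$ for $q<0$, and $\bH^q_j(\cY_1')=0$ for $q<-1$. By Proposition \ref{real} (iii) we get $\sD\otimes\mult\simeq\bH^{-1}(\Psi^\bullet(\Omt))$, and $\bH^q(\Psi^{\le j}(\Omt))=0$ for $q<-1$ and all $j$.

By Serre duality on the Stein space $\Omt$, the dual of $\Psi^{\le j}(\Omt)$ is the complex of $\mathbb G_m$-invariant forms of degree $\geq n-j$, shifted by $n$. Write $H^q_s=H^q(X,\Omega_X^{\ge s}\otimes\xi)_\m$. The Gysin sequence of $\Omt\to\Omega$ reads
$$H^{q-2}_{s-1}\to H^q_s\to\bH^{q-n}(\Psi^{\le n-s}(\Omt))\to H^{q-1}_{s-1}.$$
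By induction on $q$, $H^q_s=0$ for $q\le n-2$ and all $s$. So the middle arrow is an isomorphism for $q=n-1$, and the lemma follows.
\end{proof}

Recall that $D$ is a twist of a $(\varphi,N)$-module with $N^{n-1}\neq0$. So $D_{\dR}$ is a sum of $n$ lines, one for each slope, and $N$ maps each line onto the previous one. Call a grading by slopes together with an operator $N$ a \emph{marking}. The only automorphisms of $D_{\dR}$ which preserve its marking are the scalars.

\begin{prop}\label{kappa}
There is an isomorphism $\kappa:D_{\dR}\to\sD$, independent of the global datum, such that $\Phi_j=\theta(\kappa(\Fil_j)\otimes\mult)$ for all $j$.
\end{prop}

Whether $\rho$ or $\rho^\vee$ occurs in the cohomology of $X$ depends on sign conventions, but not on the global datum. We have stated the proposition for $\rho$. In the other case one replaces $\pi^j$ by $\pi^{n-j}$ in \S~\ref{end} and uses $\wedge^{n-j}D_{\dR}^\vee\simeq\wedge^jD_{\dR}$, which matches the two Pl\"ucker lines.

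\begin{proof}
The variety $X$ has the semi-stable model $\coprod\Gamma_i\backslash\widehat\Omega$, where $\widehat\Omega$ is Deligne's formal scheme. We view $\xi$ as a locally constant $F$-isocrystal on it. The Hyodo--Kato isomorphism (\cite{HK}) then gives a marking of $H^{n-1}_{\dR}(X,\xi)_\m$.

\smallskip\noindent{\bf Step 1.} We show that, via $\theta$, this marking comes from a marking of $\sD$ which does not depend on the global datum.

Let $S$ be the completed divided power envelope of $\mathbb Z_p[u]\to\mathbb Z_p$, $u\mapsto p$. Let $\mathcal R$ be the complex of sheaves on $\widehat\Omega$ which computes the log-crystalline cohomology of the special fibre over $S$, with $p$ inverted. It carries $\varphi$, $N$ and a specialization map to the de Rham complex, all compatible with $\Gb$. On a quasi-compact open of the log special fibre, an open subgroup of $\Gb$ acts trivially. So $\Gb$ acts smoothly on $\mathcal R$.

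For a smooth representation $A$, let $\mathbb M(A)$ be the smooth equivariant cohomology of $A\otimes\mathcal R$ in degree $n-1$. It is computed by a finite \v Cech complex indexed by the orbits of faces of the building, so it commutes with direct sums. For $A=\mathcal A$ it is the log-crystalline cohomology of $X$ over $S$ with coefficients in $\xi$. The part at $\m$ of the latter is therefore $\mathbb M(\St)\otimes\mult$.

By \cite[\S~5]{HK} and \cite[\S~4.4]{Ts}, Hyodo--Kato cohomology is the part of the cohomology over $S$ on which $N$ is nilpotent, and the Hyodo--Kato isomorphism is the specialization map. So the Hyodo--Kato cohomology at $\m$ is $D_0\otimes\mult$, where $D_0\subseteq\mathbb M(\St)$ is a $(\varphi,N)$-module defined purely locally.

The specialization map is a map of continuous $\Gb$-complexes, since before inverting $p$ it is a limit of maps of discrete equivariant sheaves. Followed by pull-back to $\Omt$ and Serre duality, it gives a purely local map
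$$D_0\to\Ext^{-1}_{\rm cont}(\Psi^\bullet(\Omt),\St),$$
where $\Ext_{\rm cont}$ is computed in solid representations of $\Gb$. For smooth $A$ there is a spectral sequence from $\Ext^*_{\rm sm}(A,\St)\otimes H^*(\g,E)$ to $\Ext^*_{\rm cont}(A,\St)$ (\cite{RR}). So the vanishing in low degrees used for Lemma \ref{theta} also holds for $\Ext_{\rm cont}$, and the target is $\Ext^{-1}_{\rm cont}(\Psi^\bullet(\cY_1),\St)=\sD$. An element of $\mult$ maps both sides to the cohomology of $X$ by restriction to the $\Gamma_i$. Hence the Hyodo--Kato isomorphism is the composite
$$D_0\otimes\mult\to\sD\otimes\mult\xrightarrow{\ \theta\ }H^{n-1}_{\dR}(X,\xi)_\m.$$
In particular $D_0\to\sD$ is an isomorphism. It gives the required marking.

\smallskip\noindent{\bf Step 2.} We show that $H^{n-1}_{\dR}(X,\xi)_\m$, with its marking and the $\Phi_j$, becomes isomorphic to a sum of copies of $(D_{\dR},\Fil_\bullet)$ after an extension of scalars.

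Let $\mathbf G'$ be the inner form of $\mathbf G$ which has signature $(1,n-1)$ at one infinite place, is the unit group of the division algebra of invariant $1/n$ at $\wp$, and agrees with $\mathbf G$ elsewhere. Let $\mathrm{Sh}$ be the Shimura variety of its similitude group, with maximal level at $\wp$. By \cite[Th.~6.50]{RZ}, over $\breve{\mathbb Q}_p$ the finite \'etale cover
$$\mathbf G(F^+)\backslash\big(\Omega\times\mathbb Z\times\mathbf G(\A^{\infty,\wp}_{F^+})/U^\wp\big)$$
of $X$ is a union of components of $\mathrm{Sh}$, compatibly with the Hecke operators and the semi-stable models. The smooth character in $\xi$ is trivial on the stabilizers of the components, since the determinant is trivial there by neatness.

Over $\widehat\Omega$ the reduction of the universal abelian scheme is isogenous to a constant one. So the $F$-isocrystal attached to $\xi$ on $\mathrm{Sh}$ is our locally constant one, up to a constant twist of rank one. We apply the semi-stable comparison theorem \cite{Ts} to the powers of the abelian scheme. It shows that $H^{n-1}_{\dR}(X,\xi)_\m$, with its marking and its Hodge filtration, is up to twist a direct summand of $D_{\rm st}$ of $H^{n-1}_{\text{\'et}}(\mathrm{Sh},\xi)_\m$. The Hodge filtration is induced by the stupid filtration of the dual BGG complex (\cite[VI.5]{FC}), whose $n$ terms lie in distinct Hodge degrees. This complex is a direct summand of the de Rham complex, so the steps of the Hodge filtration are the $\Phi_j$ (see also \cite{KS}).

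It remains to see that the Galois representation $R$ attached to an automorphic representation occurring in $H^{n-1}_{\text{\'et}}(\mathrm{Sh},\xi)_\m$ is, on an open subgroup, a sum of copies of a twist $\rho'$ of $\rho$. For the semi-simplification this is \cite[Th.~1]{Ko}. For semi-simplicity we follow \cite{Ne}. By the congruence relation \cite{We} and Chebotarev's theorem, $R(g)$ is killed by the characteristic polynomial of $\rho'(g)$ for $g$ in an open subgroup.

Let $\mathcal G$ be the identity component of the Zariski closure of the image of $R$. As the Hodge--Tate weights are distinct, a general element of $\mathcal G$ has distinct eigenvalues on $\rho'$, hence is semi-simple. So a maximal torus has no zero weight on the Lie algebra of the unipotent radical. Every irreducible constituent of this Lie algebra occurs in $\rho'\otimes\rho'^\vee$. Now $\rho'$ is irreducible on every open subgroup, because it is semi-simple there and $N^{n-1}\ne0$. So these constituents have their weights in the root lattice, and each has a zero weight. The unipotent radical is therefore trivial, and $R$ is semi-simple.

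\smallskip\noindent{\bf Step 3.} By Steps 1 and 2 there is an isomorphism of marked spaces $\kappa:D_{\dR}\to\sD$, unique up to a scalar. Every isomorphism of marked spaces $D_{\dR}^{\oplus m}\to\sD\otimes\mult$ is the tensor product of $\kappa$ with an isomorphism of multiplicity spaces. The proposition follows from Step 2.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}

We combine the contraction argument with Lemma \ref{degree}.

Let $T$ be the translation functor which sends $Y$ to the summand of $Y\otimes L$ with the generalized infinitesimal character of $L$. It is an equivalence between the two categories of admissible representations concerned (\cite{JLS}), and $T(\St)=\pi^{\alg}$. We put $\pi^j(\underline h,D)=T(\pi^j)$ and define (\ref{iso}) by Theorem \ref{local} (i) and $\wedge^j\kappa$. (If there is no non-critical global datum, any $\kappa$ will do.) Let $\ell$ be a generator of $\wedge^j\kappa(\Fil_j)$.

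\smallskip\noindent{\bf Step 1.} For $1\le i\le j$, let $Q_i\subseteq\wedge^i\sD\otimes\mult$ be the image of $\bH_j^{-i}(\cY_i)$ in $\bH^{-i}_n(\cY_i)$. By Lemma \ref{theta} and Proposition \ref{kappa}, $Q_1\subseteq\kappa(\Fil_j)\otimes\mult$. The extension $\cE_{i,a}$ gives compatible connecting maps for $\bH_j$ and $\bH_n$. For $\bH_n$ this map is the contraction with $\epsilon_a$, up to sign, by Lemma \ref{quiver} (ii). So all contractions send $Q_i$ into $Q_{i-1}$. Hence all $(j-1)$-fold contractions send $Q_j$ into $\kappa(\Fil_j)\otimes\mult$, which means that
$$Q_j\subseteq\ell\otimes\mult.$$

\smallskip\noindent{\bf Step 2.} Let $S_b$ be a constituent of $\cY_j/S_{b(j)}$ with $\bH^*_j(S_b)\neq0$. By Lemma \ref{degree}, $I=[1,k]$ with $k\le j$. If $v(b)=0$, then (\ref{walls}) gives $k=j$ and $u(b)=0$, that is $b=b(j)$. So $v(b)\geq1$, and $\bH^q_j(S_b)=0$ for $q\le1-j$. Therefore
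$$\bH_j^{-j}(\cY_j)\xrightarrow{\ \sim\ }\bH^{-j}_j(S_{b(j)})=\mult.$$
This isomorphism is the map to $\wedge^j\sD\otimes\mult$ followed by evaluation at $\epsilon_1\wedge\dots\wedge\epsilon_j$. With Step 1 we deduce that $\ell(\epsilon_1\wedge\dots\wedge\epsilon_j)\neq0$ and that $\bH_j^{-j}(\cY_j)$ maps isomorphically onto $\ell\otimes\mult$. In particular it is killed by $\m$. Since $\Psi^{\le j}(\cY_j)$ is quasi-isomorphic to $(\Theta/B)[-j]$, this says that restriction to $Z/B$ is an isomorphism
\begin{equation}\label{final}
\Hom_G\big((\Theta/B)\otimes L,\Sh[\m]\big)\xrightarrow{\ \sim\ }\ell\otimes\mult.
\end{equation}

\smallskip\noindent{\bf Step 3.} By Proposition \ref{invisible}, $\bH^0$ vanishes on every constituent of $\Theta$ other than $\St$. So the morphisms in (\ref{final}) factor through $(\Theta/K)\otimes L$, and then through $\pi^j_\ell\otimes L$. Hence every $f\in\mult$ extends uniquely to $T(\pi^j_\ell)$, and a non-zero $f$ does not extend to $T(\pi^j_{\ell'})$ if $\ell'\notin E\ell$. By Theorem \ref{local} (iii), the socle of $T(\pi^j_\ell)$ is $\pi^{\alg}$. So the extension of a non-zero $f$ is injective. This proves (i).

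By Theorem \ref{local} (ii), the socles of $\pi^1,\dots,\pi^{n-1}$ are irreducible and pairwise non-isomorphic. So the socle of the amalgamated sum $\pi(\rho_p)$ is again $\pi^{\alg}$. The morphism $\pi(\rho_p)\otimes\mult\to\Sh[\m]$ is injective on the socle, hence injective. This proves (ii).\qed

\end{document}
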